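\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\dd}{\,{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\bom}{\bar\omega}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

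\title{Merging of viscous vortex crystals in a disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional Navier-Stokes equations in a disc with a free-slip wall, starting from $N\geq2$ equal point vortices on a regular polygon. We prove that the vortices merge on the diffusive time scale, with upper and lower bounds that do not depend on the Reynolds number. Up to a fixed fraction of the diffusive time, the solution is close to a rotating polygon of Lamb-Oseen vortices. After a fixed multiple of that time it is a single radial vortex, up to an error that is exponentially small in a power of the Reynolds number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two vortices of the same sign in a slightly viscous fluid turn around each other many times, and then fuse within a few revolutions. Experiments and simulations indicate that the waiting time is set by diffusion. The fusion starts when the cores reach a definite fraction of their mutual distance, and this fraction is almost insensitive to the Reynolds number \cite{MZM,MLL}. The same event is expected to end the life of the polygonal arrays known as \emph{vortex crystals}, which are seen in electron plasmas confined in a cylinder \cite{Fine} and at the poles of Jupiter \cite{Adriani}.

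The rigorous theory describes what happens well before this event, and what happens as time tends to infinity. The early stage is governed by the point-vortex dynamics \cite{Gallay11,DG,ZZ,DD}, but these results stop at a fraction of the diffusive time that vanishes with the viscosity. The final state in the plane is a Lamb-Oseen vortex \cite{GW}. In this paper we locate the merging itself, for a polygon of equal vortices in a circular container. This includes the co-rotating pair.

\subsection{Mathematical setting}
Let $\DD$ be the unit disc. We impose the free-slip condition of Lions \cite{Lions}: the velocity is tangent to $\de\DD$ and the vorticity vanishes there. Let $\nu$ be the viscosity and $\Gamma>0$ the circulation of one vortex. We measure the vorticity in units of $\Gamma$ and set
\[
\delta:=\frac{\nu}{\Gamma},\qquad s:=\nu t .
\]
The Navier-Stokes equations then read
\begin{equation}\label{eq:NS}
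\begin{cases}
\de_s\omega+\delta^{-1}u\cdot\nabla\omega=\Delta\omega &\text{in }\DD,\\
u=(\de_2\psi,-\de_1\psi),\quad -\Delta\psi=\omega &\text{in }\DD,\\
\psi=\omega=0&\text{on }\de\DD .
\end{cases}
\end{equation}
Here $\delta$ is the inverse Reynolds number. The advection time corresponds to $s=\delta$ and the diffusive time to $s=1$. We identify $\RR^2$ with $\mathbb C$ and consider the datum
\begin{equation}\label{eq:datum}
\sum_{j=1}^N\delta_{z_j},\qquad z_j=\rr\,Q^j,\qquad Q:=e^{2\pi i/N},
\end{equation}
where $N\geq2$ and $\rr\in(0,1)$. As a system of point vortices, this polygon rotates rigidly \cite{Havelock}, with angular speed $\mathsf a/\delta$, where
\[
\mathsf a=\frac{1}{2\pi\rr^2}\Big(\frac{N-1}{2}+\frac{N\rr^{2N}}{1-\rr^{2N}}\Big).
\]
We treat point vortices and small Gaussian cores together.

\begin{definition}\label{def:crystal}
For $s_0>0$, the \emph{viscous crystal of initial age $s_0$} is the function $\omega$ which solves the Dirichlet heat equation with datum \eqref{eq:datum} for $s\leq s_0$, and solves \eqref{eq:NS} for $s\geq s_0$. A viscous crystal of initial age $0$ is any limit point of these functions as $s_0\to0$, with $\delta$ fixed.
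\end{definition}

Such limit points exist and solve \eqref{eq:NS} with datum \eqref{eq:datum}, see Section~\ref{sec:prelim}. We write
\[
G_s(x)=\frac{1}{4\pi s}e^{-|x|^2/(4s)}
\]
for the Lamb-Oseen profile, and $\lambda_1$ for the first Dirichlet eigenvalue of $\DD$.

\subsection{Main results}
In the whole plane, Dolce and Donati \cite[Theorem 1.2]{DD} proved that the solution issued from \eqref{eq:datum}, possibly with a central vortex, stays close to a rotating polygon of Lamb-Oseen vortices for $s\lesssim\delta^{1-\sigma}$, for every $\sigma<1$. In \cite[Remark 1.3]{DD} they point out that $\sigma=1$ is beyond their method, and that an abrupt merging is expected when $s$ is of order one. In the disc we reach $\sigma=1$, and we prove that the merging takes place.

\begin{theorem}\label{th:main}
Let $N\geq2$ and $\rr\in(0,1)$. There exist constants $0<s_1<s_2$ and $c,C>0$, depending only on $N$ and $\rr$, such that the following holds for every $\delta\in(0,1]$ and every viscous crystal $\omega$ of initial age $s_0\in[0,s_1)$.
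\begin{enumerate}[label=\rm(\roman*)]
\item \emph{Persistence.} There is a $C^1$ function $\alpha$ such that, with $\zeta_j(s)=e^{i\alpha(s)}z_j$, for all $s\in(s_0,s_1]$,
\begin{gather}
\Big\|\omega(s)-\sum_{j=1}^NG_s(\cdot-\zeta_j(s))\Big\|_{L^1(\DD)}\leq Cs^{1/7},\qquad
\int_\DD\min_j|x-\zeta_j(s)|^2\,\omega(x,s)\dd x\leq Cs,\label{bd:persist}\\
|\delta\alpha'(s)-\mathsf a|\leq Cs^{1/7}.\label{bd:speed}
\end{gather}
\item \emph{Merging.} There is a radial solution $\bom$ of the Dirichlet heat equation on $[s_2,\infty)$, strictly decreasing in $|x|$, such that for all $s\geq s_2$,
\begin{equation}\label{bd:merge}
\|\omega(s)-\bom(s)\|_{L^2(\DD)}\leq C\exp\big(-c\,\delta^{-1/20}\big),\qquad
\bom(x,s)\geq c\,e^{-\lambda_1s}(1-|x|^2).
\end{equation}
\end{enumerate}
\end{theorem}

The lower bound in \eqref{bd:merge} shows that the flow has not died out at time $s_2$: its Reynolds number is still of order $\delta^{-1}$. The theorem determines the order of the merging time for a wide range of thresholds. Let $\cP_0$ denote the angular average.

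\begin{corollary}\label{cor:time}
Let $\omega$ be a viscous crystal of initial age $0$, and let $T_\eta$ be the first time $t$ at which $\|\omega-\cP_0\omega\|_{L^1}\leq\eta$. If $s_1$ is chosen small enough and $C$ large enough, then
\[
\frac{s_1}{\nu}\leq T_\eta\leq\frac{s_2}{\nu}\qquad\text{whenever}\qquad C\exp(-c\,\delta^{-1/20})\leq\eta\leq1 .
\]
\end{corollary}

Part (ii) does not depend on the crystal structure. We call a function \emph{symmetric} if it is invariant under the rotation $Q$, for some $N\geq2$.

\begin{theorem}\label{th:global}
For every $\kappa\in(0,1)$ there exist $s_2,c,C>0$ with the following property. Let $\delta>0$, and let $\omega$ solve \eqref{eq:NS} with a nonnegative symmetric datum $\omega^{in}\in L^2(\DD)$ such that
\[
\int_\DD\omega^{in}\dd x\leq1,\qquad\int_\DD(1-|x|^2)\,\omega^{in}\dd x\geq\kappa .
\]
Then the conclusion of Theorem~\ref{th:main}{\rm(ii)} holds.
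\end{theorem}

The main ingredient is a local result, in which the perturbation has no sign and its admissible size is independent of $\delta$. Let $\phi_j(x)=J_0(\sqrt{\lambda_j}|x|)$, $j\geq1$, be the radial Dirichlet eigenfunctions. For $f=\sum c_j\phi_j$ we put $\|f\|_*=\sum\lambda_j^2|c_j|$. For $A\geq1$ we define a class of monotone vortices by
\[
\cA_A:=\big\{\bom\text{ radial}\ :\ \|\bom\|_*\leq A,\quad -\bom'(r)/r\geq1/A\ \text{ on }(0,1]\big\}.
\]

\begin{theorem}\label{th:local}
For every $A\geq1$ there exist $\eps_*,\delta_*,T,C>0$ with the following property. Let $\delta\leq\delta_*$ and $\bom^{in}\in\cA_A$, and let $\omega$ solve \eqref{eq:NS} with a symmetric datum such that
\[
\eps:=\|\omega^{in}-\bom^{in}\|_{L^2}\leq\eps_* .
\]
For every $\tau\in(0,T/2]$, the interval $[C\eps^{1/10}+\tau,T]$ is nonempty, and on it there is a radial solution $\bom$ of the Dirichlet heat equation such that
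\[
\|\omega(s)-\bom(s)\|_{L^2}\leq C\eps\,2^{-\tau\delta^{-1/20}},\qquad
\|\bom(s)-e^{s\Delta}\bom^{in}\|_*\leq C\eps^{2/3}.
\]
\end{theorem}

\begin{remark}[Finite-time extinction]
Under the heat equation, the non-radial part of the crystal decays exponentially in $s$ and never vanishes. By Theorem~\ref{th:main}, in the limit $\delta\to0$ it is of order one for $s\leq s_1$ and exactly zero for $s\geq s_2$. Theorem~\ref{th:local} says that the last stage is abrupt: a remainder of size $\eps$ disappears in a time $\cO(\eps^{1/10})$.
\end{remark}

\begin{remark}[What is not proved]\label{rem:limits}
We do not settle the question of \cite{DD} in the whole plane. There, a very small amount of vorticity could in principle travel far away and carry off a finite part of the angular momentum at almost no energy cost. The wall rules this out, see \eqref{bd:wall}. Part (i) does not cover a central vortex, and on the time range of \cite{DD} it is much less precise than their expansion. We do not describe the solution between $s_1$ and $s_2$. The exponents $1/7$, $1/10$ and $1/20$ have not been optimized.
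\end{remark}

\subsection{Comparison with previous results}
The proofs in \cite{DG,ZZ,DD} construct an accurate approximate solution and control the remainder by the viscous version of Arnold's method developed in \cite{GS}. The residual of the approximation is multiplied by $\delta^{-1}$, which is why the core size must be a small power of $\delta$. Related problems for expanding configurations are studied in \cite{DT}. For part (i) we use no approximate solution. We only use quantities that the advection conserves exactly, so that $\delta$ does not appear in the bounds \eqref{bd:persist}.

Several ingredients of this argument have precedents. Controlling concentrated Euler vortices by their energy goes back to Turkington \cite{Turkington}. It was used for several nearly circular vortices by Meyer \cite{Meyer}, and in bounded domains by Cao and Wang \cite{CaoWang}. The radius of the polygon is fixed by the angular momentum, as in \cite{DD}. Sharp drift-independent $L^p$ bounds were derived from the logarithmic Sobolev inequality by Carlen and Loss \cite{CL}, and a comparison with the heat kernel identifies the solution issued from one Dirac mass in \cite{GGL}. We need a version of these bounds that detects $N$ separate cores. It implies that the crystal cannot lose energy faster than $N$ Lamb-Oseen vortices, up to a bounded rate, and this forces each core to be nearly Gaussian.

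Theorem~\ref{th:local} is a statement about enhanced dissipation. The classical quantitative results, such as \cite{BMV} for the Couette flow and \cite{Gallay18} for the Lamb-Oseen vortex, give much faster relaxation. They require either Gevrey regularity or a size that vanishes with the viscosity. Some such restriction is unavoidable, since at low regularity there are nontrivial steady Euler flows arbitrarily close to a shear flow \cite{LinZeng}. We allow a small fraction of the diffusive time instead. Our proof combines three known tools:
\begin{itemize}
\item the Lyapunov functional made of the angular momentum and a Casimir \cite{MP};
\item Howard's change of unknown in the Rayleigh equation \cite{Howard};
\item the principle that relaxation is enhanced when there are no regular eigenfunctions \cite{CKRZ,LinXu}.
\end{itemize}
The additional idea is to iterate, replacing the radial reference flow at each step, with time steps whose sum is finite. To enter the regime of Theorem~\ref{th:local} we use the monotonicity of the Dirichlet quotient \cite{FS,MW}, which positivity makes quantitative.

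\subsection{Plan of the paper}
Section~\ref{sec:prelim} collects the exact balance laws. Theorem~\ref{th:main}(i) is proved in Section~\ref{sec:persist} and Theorem~\ref{th:local} in Section~\ref{sec:local}. These two sections are independent. In Section~\ref{sec:global} we prove Theorem~\ref{th:global} and complete the proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:time}.

\section{Notations and balance laws}\label{sec:prelim}

We write $\|\cdot\|_p$ for the $L^p$ norm, $\|\cdot\|=\|\cdot\|_2$, and $\|\cdot\|_{-1}$ for the norm dual to $\|\nabla\cdot\|$ on $H^1_0(\DD)$. Polar coordinates are $(r,\theta)$. The Dirichlet heat kernel $p_h(x,y)$ satisfies $0\leq p_h(x,y)\leq G_h(x-y)$. For $|y|=\rr$ and $h\leq1$, the difference of the two kernels is at most $Ce^{-c/h}$, by the maximum principle. The Green function is
\[
\sG(x,y)=\int_0^\infty p_h(x,y)\dd h=\frac1{2\pi}\log\frac{|1-x\bar y|}{|x-y|}.
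\]
For data in $L^2(\DD)$, system \eqref{eq:NS} has a unique global solution, continuous in $L^2$ and smooth for positive times \cite{Lions}. It preserves nonnegativity and symmetry.

\begin{lemma}\label{lem:laws}
Solutions of \eqref{eq:NS} satisfy
\begin{equation}\label{eq:laws}
\frac{\rm d}{{\rm d}s}\|\nabla\psi\|^2=-2\|\omega\|^2,\qquad
\frac{\rm d}{{\rm d}s}\|\omega\|^2=-2\|\nabla\omega\|^2,\qquad
\frac{\rm d}{{\rm d}s}\int(1-|x|^2)\,\omega=-4\int\omega .
\end{equation}
If the datum is nonnegative with mass $M_0$, then, for a universal constant $C$,
\begin{equation}\label{bd:nash}
\|\omega(s)\|_1\leq M_0,\qquad\|\omega(s)\|_\infty\leq CM_0/s .
\end{equation}
The same holds for viscous crystals, for all $s>0$.
\end{lemma}

\begin{proof}
We test \eqref{eq:NS} with $\psi$, $\omega$ and $1-|x|^2$, which all vanish on $\de\DD$. The advection term drops out in each case. For the last one this follows from
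\begin{equation}\label{eq:angular}
\int\omega\,x\cdot u=\int\omega\,\de_\theta\psi=0,
\end{equation}
since $\de_\theta$ is skew-adjoint and commutes with the Dirichlet Laplacian. The bounds \eqref{bd:nash} are Nash's estimates \cite{Nash,CL}, which hold for any divergence-free drift. Switching off the advection for $s\leq s_0$ changes nothing.
\end{proof}

Let $\mathsf K(x,y)$ be the Biot-Savart kernel of $\DD$. For $\varphi\in C_c^\infty(\DD)$, the symmetrized kernel
\[
H_\varphi(x,y)=\tfrac12\big(\nabla\varphi(x)\cdot\mathsf K(x,y)+\nabla\varphi(y)\cdot\mathsf K(y,x)\big)
\]
is bounded on $\DD\times\DD$, and solutions of \eqref{eq:NS} satisfy
\begin{equation}\label{eq:weak}
\frac{\rm d}{{\rm d}s}\int\varphi\,\omega=\frac1\delta\iint H_\varphi(x,y)\,\omega(x)\,\omega(y)\dd x\dd y+\int\omega\,\Delta\varphi .
\end{equation}
By \eqref{bd:nash} and parabolic regularity, viscous crystals converge along a sequence $s_0\to0$, uniformly on compact subsets of $\overline\DD\times(0,\infty)$, to a solution of \eqref{eq:NS}. The right-hand side of \eqref{eq:weak} is bounded uniformly in $s_0$ and $s$, so the limit attains the datum \eqref{eq:datum} weakly. The estimates of Section~\ref{sec:persist} are uniform in $s_0$ and pass to this limit.

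\section{Persistence of the crystal}\label{sec:persist}

In this section $\omega$ is a viscous crystal of initial age $s_0>0$. The constants $c,C$ depend only on $N$ and $\rr$, unless we say otherwise.

\subsection{Setting up the bootstrap}
We measure the spreading of the vortices by
\[
V(s):=1-M(s)+\min_{|\zeta|=\rr}\frac1N\int_\DD\min_j|x-Q^j\zeta|^2\,\omega(x,s)\dd x,\qquad M(s):=\frac1N\int_\DD\omega(x,s)\dd x\leq1 .
\]
The function $V$ is continuous. The heat kernel bounds give $V(s)\leq C_0s$ for $s\leq\min\{s_0,1\}$, with $C_0=C_0(N,\rr)$.

\begin{proposition}\label{prop:V}
There exist $K,s_1>0$, depending only on $N$ and $\rr$, such that $V(s)\leq Ks$ on $(0,s_1]$.
\end{proposition}

We take $K\geq\max\{1,2C_0\}$ and $s_1$ such that $K^2s_1$ is small. We fix $s\leq s_1$ and assume
\begin{equation}\label{boot}\tag{B}
V(s')\leq Ks'\qquad\text{for all }s'\in(0,s].
\end{equation}
It is enough to deduce that $V(s)\leq Ks/2$. Until this is done, the constants $c,C$ are independent of $K$.

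At each time, let $\zeta$ be a minimizer in the definition of $V$, let $S\subset\DD$ be the sector of opening $2\pi/N$ bisected by $\zeta$, and put
\[
f:=\omega\,\mathbf 1_S ,
\]
regarded as a function on $\RR^2$. We fix $\rho>0$, depending only on $N$ and $\rr$, such that $B(\zeta,3\rho)\subset S$, and we write $B=B(\zeta,\rho)$. By symmetry, $\int f=M$ and $\|f\|_p^p=N^{-1}\|\omega\|_p^p$. The points of $S$ are closer to $\zeta$ than to its rotations, so \eqref{boot} gives
\begin{equation}\label{bd:tail}
1-M+\int|x-\zeta|^2f\leq Ks,\qquad\int_{S\setminus B}f\leq CKs .
\end{equation}
The last identity in \eqref{eq:laws} gives $\int(1-|x|^2)f=1-\rr^2+\cO(s)$, and therefore
\begin{equation}\label{bd:radius}
\Big|\int(|x|^2-\rr^2)f\Big|\leq CKs .
\end{equation}

\subsection{Sharp bounds for one core}
The first step says that, whatever the advection does, a core cannot be noticeably more concentrated than the Lamb-Oseen vortex of the same age.

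\begin{lemma}\label{lem:Lp}
Assume \eqref{boot}. With $\sigma:=se^{-CKs}$, we have
\begin{align}
&\|f\|_p\leq\|G_\sigma\|_p&&\text{for all }p\in[1,2],\label{bd:Lp}\\
&\iint G_h(x-y)f(x)f(y)\dd x\dd y\leq\frac1{4\pi(h+2\sigma)}&&\text{for all }h>0 .\label{bd:heat}
\end{align}
\end{lemma}

\begin{proof}
We use the logarithmic Sobolev inequality \cite{Gross}, \cite[Theorem 8.14]{LL}: if $g\in H^1(\RR^2)$, $\mu=\int g^2$ and $a>0$, then
\begin{equation}\label{eq:LSI}
\int g^2\log g^2\leq a\int|\nabla g|^2-\mu\log(\pi e^2a)+\mu\log\mu .
\end{equation}

\emph{Step 1: a version for $N$ cores.} Let $g\in H^1_0(\DD)$ be invariant under $Q$, with $\int g^2=N$, and put $\beta=\int_{S\setminus B}g^2$. Choose a smooth partition $\chi_0^2+\chi_1^2+\dots+\chi_N^2=1$, where $\chi_1,\dots,\chi_N$ are rotated copies of each other, and $\chi_j$ equals $1$ on $Q^jB$ and is supported in $B(Q^j\zeta,2\rho)$. We have
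\begin{align*}
\sum_j\int|\nabla(\chi_jg)|^2&=\int|\nabla g|^2+\int g^2\sum_j|\nabla\chi_j|^2,\\
\sum_j\int\chi_j^2g^2\log(\chi_j^2g^2)&=\int g^2\log g^2+\int g^2\sum_j\chi_j^2\log\chi_j^2 ,
\end{align*}
and the last term of each line is $\cO(\beta)$. The masses $\mu_j=\int\chi_j^2g^2$ satisfy $\mu_j\leq1$ for $j\geq1$, and $\mu_0\leq N\beta\leq N$. Hence $\sum\mu_j\log\mu_j\leq C\beta$. Applying \eqref{eq:LSI} to each $\chi_jg$ and summing, we obtain for $a\leq4$
\begin{equation}\label{eq:LSIN}
\frac1N\Big(\int g^2\log g^2-a\int|\nabla g|^2\Big)\leq-\log(\pi e^2a)+C\beta .
\end{equation}

\emph{Step 2: proof of \eqref{bd:Lp}.} The case $p=1$ is clear. Fix $k\in(0,1/(2s)]$. For $s'\in(0,s]$ define $p=p(s')$ by $\vartheta:=1-1/p=ks'$, and put
\[
y(s')=\log\|f(s')\|_p,\qquad y_G(s')=\log\|G_{s'}\|_p=-\vartheta\log(4\pi s')+(1-\vartheta)\log(1-\vartheta).
\]
The function $y$ depends only on $\int\omega^p$, to whose evolution the advection does not contribute. With $g^2=\omega^p/\|f\|_p^p$ and $a=4s'/p$, a direct computation gives
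\[
y'=\frac kN\Big(\int g^2\log g^2-a\int|\nabla g|^2\Big),\qquad y_G'=-k\log(\pi e^2a).
\]
By \eqref{eq:LSIN}, $(y-y_G)'\leq Ck\beta$. At times when $y>y_G$ we have $\int f^p\geq(4\pi s')^{1-p}/p$. By \eqref{bd:nash} and \eqref{bd:tail} we also have $\int_{S\setminus B}f^p\leq CKs'(s')^{1-p}$. So $\beta\leq CKs'$ at those times.

As $s'\to0$ we have $y_G\to0$ and $y\leq\vartheta\log(C/s')\to0$. Integrating, we find $y(s)\leq y_G(s)+CK\vartheta(s)s$. This is \eqref{bd:Lp} for the exponent $p(s)$, which ranges over $(1,2]$ as $k$ varies.

\emph{Step 3: proof of \eqref{bd:heat}.} We repeat the computation for the solution $e^{(s'-\sigma)\Delta}f$ of the heat equation in $\RR^2$, for $s'\in[\sigma,\sigma+h/2]$, with $k=1/(2\sigma+h)$. We now use \eqref{eq:LSI} directly, so there is no error term and $y-y_G$ is nonincreasing. It is nonpositive at $s'=\sigma$ by \eqref{bd:Lp}, and $p=2$ at the final time. Thus $\|e^{h\Delta/2}f\|_2^2\leq\|G_{\sigma+h/2}\|_2^2$, which is \eqref{bd:heat}.
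\end{proof}

\subsection{The energy deficit}
Define
\[
q(h):=1-\iint e^{-|x-y|^2/(4h)}f(x)f(y)\dd x\dd y,\qquad
D:=\int_0^1\Big(q(h)-\frac{2\sigma}{h+2\sigma}\Big)\frac{{\rm d}h}h .
\]
The function $q$ is nonincreasing, and \eqref{bd:heat} says that the integrand of $D$ is nonnegative. Up to a constant factor, $D$ is the amount by which the self-energy of the core falls short of that of $G_\sigma$.

\begin{lemma}\label{lem:D}
Assume \eqref{boot}. Then $D\leq C_1Ks$, with $C_1=C_1(N,\rr)$.
\end{lemma}

\begin{proof}
Let $\cE=N^{-1}\|\nabla\psi\|^2$ and
\[
W(x,y):=\sum_{j=0}^{N-1}\sG(x,Q^jy)-\int_0^1G_h(x-y)\dd h .
\]
By symmetry and the definition of $D$,
\begin{equation}\label{eq:split}
\cE(s)=\frac1{4\pi}\Big(\log\frac{1+2\sigma}{2\sigma}-D\Big)+\iint W(x,y)f(x)f(y)\dd x\dd y .
\end{equation}
The function $\int_0^1G_h(x)\dd h+\frac1{2\pi}\log|x|$ is smooth, so $W$ is smooth on $\overline B\times\overline B$. Moreover $W$ is symmetric in $(x,y)$ and invariant under simultaneous rotations. Hence $W_*:=W(\zeta,\zeta)$ depends only on $N$ and $\rr$, and $\nabla_xW(\zeta,\zeta)=\nabla_yW(\zeta,\zeta)=\varpi\zeta$ for a real constant $\varpi$.

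\emph{Lower bound for the energy.} For $s'\leq s_0$ we have $\cE(s')=\sum_j\int_{2s'}^\infty p_h(z_N,z_j)\dd h$. Therefore
\[
\cE(s')-\frac1{4\pi}\log\frac1{2s'}\longrightarrow W_*\qquad\text{as }s'\to0 .
\]
By \eqref{eq:laws} and \eqref{bd:Lp} with $p=2$, we have $\cE'=-2\|f\|^2\geq-(4\pi s')^{-1}-CK$ on $(0,s]$. It follows that
\begin{equation}\label{bd:Elow}
\cE(s)\geq\frac1{4\pi}\log\frac1{2s}+W_*-CKs .
\end{equation}

\emph{Upper bound for the interaction.} We claim that, for $x,y\in S$,
\begin{align*}
W(x,y)\leq W_*&+\varpi\,\zeta\cdot(x-\zeta)+\varpi\,\zeta\cdot(y-\zeta)+C|x-\zeta|^2+C|y-\zeta|^2\\
&+C\,\mathbf 1_{\{x\notin B,\,y\notin B\}}\sum_{j=1}^{N-1}\log\frac2{|x-Q^jy|}.
\end{align*}
On $B\times B$ this is Taylor's formula. Elsewhere the quadratic terms dominate any constant. We then use that $2\pi\sG(x,y)\leq\log(2/|x-y|)$, and that $|x-Q^jy|\geq2\rho$ for $1\leq j<N$ as soon as $x\in B$ or $y\in B$.

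We integrate this inequality against $f(x)f(y)$. Since $2\zeta\cdot(x-\zeta)=|x|^2-\rr^2-|x-\zeta|^2$, the first line contributes at most $W_*+CKs$, by \eqref{bd:tail} and \eqref{bd:radius}. By H\"older's inequality, \eqref{bd:tail} and \eqref{bd:nash}, the second line contributes at most
\[
C\|f\|_{L^1(S\setminus B)}\|f\|_{L^{4/3}(S\setminus B)}\leq CKs\,(Ks)^{3/4}s^{-1/4}\leq CKs .
\]
Inserting these bounds in \eqref{eq:split} and comparing with \eqref{bd:Elow} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
Since the integrand of $D$ is nonnegative and $q$ is nonincreasing, we have for every $h_0\in(0,1)$
\[
q(1)\log\frac1{h_0}-\frac{2s}{h_0}\leq D\leq C_1Ks .
\]
Let $z_*=M^{-1}\int xf$. Because $|x-y|\leq2$ on the support of $f(x)f(y)$, and $M\geq1/2$,
\begin{equation}\label{bd:wall}
q(1)\geq1-M^2+c\iint|x-y|^2f(x)f(y)\dd x\dd y\geq c\Big(1-M+\int|x-z_*|^2f\Big).
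\end{equation}
From $M|z_*|^2=\int|x|^2f-\int|x-z_*|^2f$, \eqref{bd:tail} and \eqref{bd:radius} we get
\begin{equation}\label{bd:zstar}
\big||z_*|-\rr\big|\leq CKs .
\end{equation}
Using $\rr z_*/|z_*|$ as a competitor in the definition of $V$, we conclude that
\[
V(s)\leq C_2\,q(1)+CK^2s^2\leq\frac{C_2}{\log(1/h_0)}\Big(C_1K+\frac2{h_0}\Big)s+CK^2s^2 ,
\]
with $C_2=C_2(N,\rr)$. We choose first $h_0$ so that $\log(1/h_0)\geq4C_1C_2$, then $K$ large, and finally $s_1$ small. This gives $V(s)\leq Ks/2$, and the proposition follows by continuity.
\end{proof}

\subsection{Gaussian profile and angular speed}
From now on $K$ is fixed, and the constants may depend on it. We decrease $s_1$ when needed.

\begin{proof}[Proof of Theorem~\ref{th:main}{\rm(i)}]
\emph{Step 1: the variance.} By Lemma~\ref{lem:D}, there is $h\in[s^{1/3},2s^{1/3}]$ such that $q(h)\leq2\sigma/h+Cs$. Let $B_1=B(\zeta,s^{1/3})$, let $M_1=\int_{B_1}f$, and let $z$ be the barycenter of $f\mathbf 1_{B_1}$. By \eqref{bd:tail},
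\[
1-M_1\leq Cs^{1/3},\qquad|z-\zeta|+|z_*-\zeta|\leq Cs^{1/2},\qquad|z-z_*|\leq Cs^{2/3}.
\]
For $x,y\in B_1$ the number $a=|x-y|^2/(4h)$ is at most $s^{1/3}$, and $1-e^{-a}\geq a(1-a)$. Therefore
\[
q(h)\geq\frac{1-s^{1/3}}{4h}\,2M_1\int_{B_1}|x-z|^2f,\qquad\text{so that}\qquad\int_{B_1}|x-z|^2f\leq4s\,(1+Cs^{1/3}).
\]

\emph{Step 2: the entropy.} Let $\tilde f=f/M$ and $1-1/p=\vartheta=s^{1/2}$. By Jensen's inequality and \eqref{bd:Lp},
\[
\int\tilde f\log\tilde f\leq\frac1\vartheta\log\|\tilde f\|_p\leq-\log(4\pi s)-1+Cs^{1/2}.
\]
Define $\Phi=|x-z|^2/(4s)$ on $B_1$ and $\Phi=3\log(1/s)$ on $\DD\setminus B_1$. Then $Z:=\int_\DD e^{-\Phi}=4\pi s+\cO(s^3)$, and the probability density $\mu=e^{-\Phi}/Z$ satisfies $\|\mu-G_s(\cdot-z)\|_1\leq Cs^2$. By Step 1, $\int\Phi\tilde f\leq1+Cs^{1/3}\log(1/s)$. Hence
\[
\int\tilde f\log\frac{\tilde f}\mu=\int\tilde f\log\tilde f+\int\Phi\tilde f+\log Z\leq Cs^{1/3}\log\frac1s .
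\]
Pinsker's inequality now gives
\begin{equation}\label{bd:pinsker}
\|f-G_s(\cdot-z)\|_1\leq Cs^{1/7}.
\end{equation}

\emph{Step 3: the angle.} Let $\varphi(x)=\chi(|x|)x^N$, where $\chi\in C_c^\infty(0,1)$ equals $1$ near $\rr$, and put $\mathsf m(s)=N^{-1}\int\varphi\,\omega=\int\varphi f$. Taylor's formula at $\zeta$ and \eqref{bd:tail} give $\mathsf m=z_*^N+\cO(s)$. In particular $\mathsf m\neq0$, and we define a $C^1$ function $\alpha$ by $\mathsf m=|\mathsf m|e^{iN\alpha}$. By \eqref{bd:zstar}, one of the points $\zeta_j=e^{i\alpha}z_j$ is within $Cs$ of $z_*$, hence within $Cs^{2/3}$ of $z$. Shifting $G_s$ by this amount costs $Cs^{1/6}$ in $L^1$. So \eqref{bd:persist} follows from \eqref{bd:pinsker} and \eqref{bd:tail}.

For the angular speed we use \eqref{eq:weak}. Since $\varphi$ is harmonic near the circle $|x|=\rr$, the last term there is $\cO(s)$. Since $H_\varphi$ is bounded, we may replace $\omega$ in the double integral by the sum of the Gaussians $G_s(\cdot-\zeta_j)$, truncated to the balls $B(\zeta_j,\rho)$, with an error $\cO(s^{1/7})$. The singular part of the self-interaction of each Gaussian vanishes by radial symmetry. What remains of the kernel is smooth, and produces the point-vortex velocity $\mathsf a\,\zeta_j^\perp$ up to $\cO(s^{1/2})$. Thus, for $s>s_0$,
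\[
\delta\,\mathsf m'=iN\mathsf a\,\mathsf m+\cO(s^{1/7}+\delta s).
\]
As $N\alpha'={\rm Im}(\mathsf m'/\mathsf m)$ and $\delta\leq1$, this proves \eqref{bd:speed}.
\end{proof}

\section{Axisymmetrization in finite time}\label{sec:local}

In this section we prove Theorem~\ref{th:local}. All constants depend only on $A$.

\subsection{Main difficulty and key idea}
Suppose that $\omega$ is within $\eps$ of a monotone radial solution. A Lyapunov functional keeps it within $C\eps$ and bounds the time average of the gradient of the perturbation, uniformly in $\delta$. The linearized Euler flow has no neutral mode with such regularity, so at most times the non-radial part is much smaller than $\eps$. The radial part of the perturbation is not damped in this way. We absorb its low frequencies into the reference solution and start again, with $\eps$ replaced by $\eps/2$. Each step lasts a positive power of $\eps$, until $\eps$ reaches $\sqrt\delta$.

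We first record some properties of the reference solutions. Regarded as a function of $r^2$, the eigenfunction $\phi_j$ has $k$-th derivative $(-\lambda_j/2)^kJ_k(z)/z^k$, where $z=\sqrt{\lambda_j}\,r$. This is bounded by $\lambda_j^k$. Hence, if $\bom$ is a radial solution of the heat equation and $\|\bom\|_*\leq2A$, then as functions of $r^2$ the profile $\bom$ is bounded in $C^2$ and $\de_s\bom$ is bounded in $C^1$. We put
\begin{equation}\label{eq:Ub}
\sU(r):=\frac1{r^2}\int_0^r\bom(\varrho)\varrho\dd\varrho,\qquad b(r):=-\frac{\bom'(r)}r=-\sU''(r)-\frac3r\,\sU'(r).
\end{equation}
Then $\sU$ is bounded in $W^{2,\infty}(\DD)$, $b$ is bounded in $W^{1,\infty}(\DD)$, and
\begin{equation}\label{bd:Ub}
\|b\|_\infty+\|\de_sb\|_\infty\leq4\|\bom\|_*,\qquad\|\de_s\sU\|_\infty\leq\|\bom\|_* .
\end{equation}
The norm $\|\cdot\|_*$ does not increase under the heat flow.

\subsection{A Lyapunov functional}

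\begin{lemma}\label{lem:stab}
Let $\bom$ be a radial solution of the Dirichlet heat equation which belongs to $\cA_{2A}$ on an interval $[s',s'']$ of length at most $1$. For every $\delta>0$ and every solution $\omega$ of \eqref{eq:NS}, the difference $w=\omega-\bom$ satisfies
\[
\sup_{[s',s'']}\|w\|^2+\int_{s'}^{s''}\|\nabla w\|^2\dd s\leq C\|w(s')\|^2 .
\]
\end{lemma}

\begin{proof}
Write $\bom=F(1-|x|^2,s)$, and extend $F(\cdot,s)$ from $[0,1]$ to $\RR$ by its tangent lines at the endpoints. Let $g(\cdot,s)$ be the inverse function. Then $c\leq g'\leq C$, the functions $g'$ and $\de_sg$ are uniformly Lipschitz in the first variable, and
\begin{equation}\label{eq:g}
g(\bom,s)=1-|x|^2,\qquad g'(\bom,s)\,\de_s\bom+(\de_sg)(\bom,s)=0 .
\end{equation}
The functional
\[
H(s)=\int_\DD\int_{\bom}^{\omega}\big(g(y,s)-(1-|x|^2)\big)\dd y\dd x
\]
is comparable to $\|w\|^2$. The advection does not contribute to its derivative, because $\int g(\omega)\,u\cdot\nabla\omega=0$ and because of \eqref{eq:angular}. Since $\Delta\omega=\Delta w+\de_s\bom$, we get
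\[
H'=\int\big(g(\omega)-g(\bom)\big)\Delta w+\int\Big(\big(g(\omega)-g(\bom)\big)\de_s\bom+\int_{\bom}^\omega\de_sg\dd y\Big).
\]
In the second integral the terms linear in $w$ cancel by \eqref{eq:g}, so it is $\cO(\|w\|^2)$. Since $w=0$ on $\de\DD$, the first integral equals
\[
-\int g'(\omega)|\nabla w|^2-\int\big(g'(\omega)-g'(\bom)\big)\nabla\bom\cdot\nabla w\leq-c\|\nabla w\|^2+C\|w\|^2 .
\]
We conclude by Gr\"onwall's lemma.
\end{proof}

\subsection{Absence of regular neutral modes}
The linearization of $u\cdot\nabla\omega$ at $\bom$ is $\de_\theta(\sU w-b\varphi)$, where $\varphi=(-\Delta)^{-1}w$ with Dirichlet condition. The next lemma says that this operator has no approximate eigenfunction of moderate $H^1$ norm in the angular modes $|m|\geq2$.

\begin{lemma}\label{lem:neutral}
Let $\bom\in\cA_{2A}$ and $\mathsf c\in\RR$. Let $w\in H^1_0(\DD;\mathbb C)$ contain only angular Fourier modes $|m|\geq2$, and put
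\[
\varphi=(-\Delta)^{-1}w,\qquad f=(\sU-\mathsf c)w-b\varphi .
\]
Then, for all $\ell\in(0,1]$ and with $C$ independent of $\mathsf c$,
\[
\|\varphi\|^2\leq C\big(\ell\,\|\nabla w\|^2+\ell^{-5}\|f\|_{-1}^2\big).
\]
\end{lemma}

\begin{proof}
Put $\mathsf V=\sU-\mathsf c$. Let $\xi\in H_0^1$ contain only modes $|m|\geq2$. We integrate by parts, use \eqref{eq:Ub}, and integrate by parts once more in $r$:
\begin{equation}\label{eq:howard}
\begin{aligned}
\int|\nabla(\mathsf V\xi)|^2-\int b\mathsf V|\xi|^2&=\int\mathsf V^2|\nabla\xi|^2+\int\frac{(\mathsf V^2)'}r|\xi|^2\\
&=\int\mathsf V^2\Big(\Big|\de_r\xi-\frac\xi r\Big|^2+\frac{|\de_\theta\xi|^2-|\xi|^2}{r^2}\Big)\geq3\|\mathsf V\xi\|^2 .
\end{aligned}
\end{equation}
This is justified by density of functions vanishing near the origin.

We apply \eqref{eq:howard} to a regularization of $w/b$. Let $J=(1-\ell^2\Delta)^{-1}$, with Dirichlet condition. It preserves the angular modes, and by the spectral theorem
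\[
\|\nabla Jg\|\leq\min\big\{\|\nabla g\|,\ \ell^{-1}\|g\|,\ \ell^{-2}\|g\|_{-1}\big\},\qquad\|g-Jg\|\leq\ell\|\nabla g\| .
\]
Set $\xi=J(w/b)$, $\varphi_\ell=(-\Delta)^{-1}(b\xi)$ and $E=\mathsf V\xi-\varphi_\ell$. Since $\mathsf Vw/b=\varphi+f/b$, we have
\[
E=J(f/b)+[\sU,J](w/b)+(J\varphi-\varphi)+(\varphi-\varphi_\ell).
\]
The commutator is $[\sU,J]=-\ell^2J(2\nabla\sU\cdot\nabla+\Delta\sU)J$. Multiplication by $1/b$ is bounded on $H_0^1$ and on $H^{-1}$. So the gradient of each of the last three terms is bounded in $L^2$ by $C\ell\|\nabla w\|$, and
\[
\|\nabla E\|\leq C\big(\ell\|\nabla w\|+\ell^{-2}\|f\|_{-1}\big).
\]
Because $b\xi=-\Delta\varphi_\ell$, the left-hand side of \eqref{eq:howard} equals ${\rm Re}\int\nabla E\cdot\nabla\overline{(E+\varphi_\ell)}$. Hence
\[
\|\mathsf V\xi\|^2\leq\|\nabla E\|^2+C\|\nabla E\|\,\|\nabla w\| .
\]
We conclude by writing $\varphi=\mathsf V\xi-E+(\varphi-\varphi_\ell)$ and using Young's inequality.
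\end{proof}

We now pass to the nonlinear evolution. We write $w_{\neq}=w-\cP_0w$.

\begin{lemma}\label{lem:average}
Let $\omega$, $\bom$ and $w$ be as in Lemma~\ref{lem:stab}, with $\omega$ symmetric. Let $I\subset[s',s'']$ be an interval of length $\sqrt\delta$, and let $I'$ be its middle half. If $\|w(s')\|+\sqrt\delta\leq\eta\leq1$, then
\[
\int_{I'}\|w_{\neq}\|^2\dd s\leq C\eta^{1/9}\int_I\|\nabla w\|^2\dd s .
\]
\end{lemma}

\begin{proof}
Let $\varphi=(-\Delta)^{-1}w$ and $v=(\de_2\varphi,-\de_1\varphi)$. The equation for $w$ is
\[
\delta\,\de_sw+\de_\theta(\sU w-b\varphi)=\delta\Delta w-\nabla\cdot(vw).
\]
Let $\chi\in C_c^\infty(I)$ satisfy $0\leq\chi\leq1$, $\chi=1$ on $I'$ and $|\chi'|\leq C/\sqrt\delta$. Let $\sU_I,b_I$ be the values of $\sU,b$ at the midpoint of $I$. Then
\begin{equation}\label{eq:frozen}
\delta\,\de_s(\chi w_{\neq})+\de_\theta\big(\sU_I\,\chi w_{\neq}-b_I\,\chi\varphi_{\neq}\big)=f,
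\end{equation}
where $f$ is the non-radial part of
\[
\delta\chi'w+\chi\Big(\delta\Delta w-\nabla\cdot(vw)+\de_\theta\big((\sU_I-\sU)w-(b_I-b)\varphi\big)\Big).
\]
By Lemma~\ref{lem:stab}, $\|vw\|\leq\|v\|_4\|w\|_4\leq C\|w\|\|\nabla w\|\leq C\eta\|\nabla w\|$. By \eqref{bd:Ub}, the coefficients $\sU_I-\sU$ and $b_I-b$ are $\cO(\sqrt\delta)$ in $L^\infty$. Therefore $\|f\|_{-1}\leq C\eta\|\nabla w\|$ on $I$.

We take the Fourier transform of \eqref{eq:frozen} in $s$ and in $\theta$, with dual variables $\varsigma\in\RR$ and $m\in\mathbb Z$. By symmetry, only $|m|\geq2$ occurs. After division by $im$, each component satisfies the hypotheses of Lemma~\ref{lem:neutral} with $\mathsf c=-\delta\varsigma/m$. We choose $\ell=\eta^{1/3}$. Plancherel's theorem then gives
\[
\int\chi^2\|\varphi_{\neq}\|^2\dd s\leq C\eta^{1/3}\int_I\|\nabla w\|^2\dd s .
\]
The lemma follows from $\|w_{\neq}\|\leq\|\varphi_{\neq}\|^{1/3}\|\nabla w_{\neq}\|^{2/3}$ and H\"older's inequality.
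\end{proof}

\subsection{The iteration}
For $L\geq1$, let $\Pi_L$ be the orthogonal projection onto the span of the $\phi_j$ with $\lambda_j\leq L^2$. There are at most $CL$ such indices, and $\|\phi_j\|\geq c\lambda_j^{-1/4}$. Hence
\begin{equation}\label{bd:Pi}
\|\Pi_Lw\|_*\leq CL^6\|w\|,\qquad\|\cP_0w-\Pi_Lw\|\leq L^{-1}\|\nabla w\| .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:local}]
We may assume $\eps>0$. Let $T=1/(32A^2)$, and put
\[
\eps_n=2^{-n}\eps,\qquad\eta_n=\eps_n+\sqrt\delta,\qquad n_*=\lfloor\tau\delta^{-1/20}\rfloor .
\]
For $0\leq n\leq n_*$ we construct times $\tau_n$ and radial solutions $\bom_n$ of the heat equation on $[\tau_n,T]$. We start from $\tau_0=0$ and $\bom_0(s)=e^{s\Delta}\bom^{in}$, and we require
\begin{gather}
\|\omega(\tau_n)-\bom_n(\tau_n)\|\leq\eps_n,\label{ind:1}\\
0\leq\tau_{n}-\tau_{n-1}\leq\eta_{n-1}^{1/10},\qquad\|\bom_{n}(\tau_{n})-\bom_{n-1}(\tau_{n})\|_*\leq C\eps_{n-1}^{2/3}\qquad(n\geq1).\label{ind:2}
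\end{gather}
Suppose that this is done up to some $n\leq n_*$. Summing \eqref{ind:2}, we find
\begin{equation}\label{bd:sum}
\tau_n\leq\sum_{k<n_*}\eta_k^{1/10}\leq C\eps^{1/10}+\tau,\qquad\sup_{[\tau_n,T]}\|\bom_n-\bom_0\|_*\leq C\eps^{2/3}.
\end{equation}
If $\eps_*$ is small, then $C\eps^{1/10}+\tau\leq T$. By \eqref{bd:Ub}, which is linear in $\bom$, we also have $\bom_n\in\cA_{2A}$ on $[\tau_n,T]$.

Let $n<n_*$ and $w=\omega-\bom_n$. The interval $[\tau_n,\tau_n+\eta_n^{1/10}]$ is contained in $[0,T]$, by the same summation. Its length is at least $\sqrt\delta$. By Lemma~\ref{lem:stab} and the pigeonhole principle, it contains an interval $I$ of length $\sqrt\delta$ such that
\[
\frac1{|I|}\int_I\|\nabla w\|^2\dd s\leq C\eta_n^{-1/10}\eps_n^2 .
\]
Take $L=\eta_n^{-1/18}$. By Lemma~\ref{lem:average} and \eqref{bd:Pi}, there is a time $\tau_{n+1}\in I'$ at which
\[
\|w-\Pi_Lw\|^2=\|w_{\neq}\|^2+\|\cP_0w-\Pi_Lw\|^2\leq C\eta_n^{1/9-1/10}\eps_n^2\leq\frac{\eps_n^2}4 ,
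\]
provided that $\eps_*$ and $\delta_*$ are small. We let $\bom_{n+1}$ be the solution of the heat equation with
\[
\bom_{n+1}(\tau_{n+1})=\bom_n(\tau_{n+1})+\Pi_Lw(\tau_{n+1}).
\]
Then \eqref{ind:1} holds at step $n+1$. So does \eqref{ind:2}, because Lemma~\ref{lem:stab} and \eqref{bd:Pi} give
\[
\|\Pi_Lw(\tau_{n+1})\|_*\leq C\eta_n^{-1/3}\eps_n\leq C\eps_n^{2/3},
\]
with a constant that depends only on $A$. This closes the induction.

We take $\bom=\bom_{n_*}$. The theorem follows from \eqref{bd:sum}, and from \eqref{ind:1} together with Lemma~\ref{lem:stab} on $[\tau_{n_*},T]$.
\end{proof}

\section{From positive data to the merged vortex}\label{sec:global}

It remains to show that a nonnegative solution approaches a multiple of $\phi_1$ in a time that does not depend on $\delta$.

\begin{lemma}\label{lem:entry}
Let $\kappa,\eps\in(0,1)$. There exist $s_3,c,C>0$, depending only on $\kappa$ and $\eps$, such that every solution as in Theorem~\ref{th:global} satisfies
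\[
\|a^{-1}\omega(s_3)-\phi_1\|\leq\eps\qquad\text{for some }a\in[c,C].
\]
\end{lemma}

\begin{proof}
Consider the Dirichlet quotient $\Lambda=\|\omega\|^2/\|\nabla\psi\|^2\geq\lambda_1$. By \eqref{eq:laws},
\[
\Lambda'=-2\,\frac{\|\nabla(\omega-\Lambda\psi)\|^2}{\|\nabla\psi\|^2}.
\]
Since $\int\omega\phi_1=\lambda_1\int\psi\phi_1$, testing with $\phi_1$ gives
\[
\|\nabla(\omega-\Lambda\psi)\|\geq c\,(\Lambda-\lambda_1)\int\omega\phi_1 .
\]
We now use positivity. We have $\psi\geq0$ and $\phi_1\geq c(1-|x|^2)$, so
\[
\int\omega\phi_1\geq c\int(1-|x|^2)\omega=4c\|\psi\|_1 .
\]
Moreover $\|\psi\|_\infty\leq C\|\omega\|$, which implies $\|\nabla\psi\|^4\leq\|\psi\|^2\|\omega\|^2\leq C\|\psi\|_1\|\omega\|^3$. In other words, $\|\psi\|_1\geq c\Lambda^{-3/2}\|\nabla\psi\|$. Altogether, for a universal $c>0$,
\begin{equation}\label{eq:Lambda}
\Lambda'\leq-c\,\Lambda^{-3}(\Lambda-\lambda_1)^2 .
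\end{equation}

At time $s=\kappa/8$, Lemma~\ref{lem:laws} gives $4\|\psi\|_1=\int(1-|x|^2)\omega\geq\kappa/2$ and $\|\omega\|^2\leq C/\kappa$. Thus $\|\nabla\psi\|\geq c\kappa$ and $\Lambda\leq\Lambda_0:=C\kappa^{-3}$ at that time. For $s>\kappa/8$, we deduce from \eqref{eq:Lambda} and \eqref{eq:laws} that
\[
\Lambda(s)-\lambda_1\leq\frac{C\Lambda_0^3}{s-\kappa/8},\qquad c\kappa\,e^{-\Lambda_0s}\leq\|\omega(s)\|\leq C\kappa^{-1/2}.
\]
Let $a\phi_1$ be the orthogonal projection of $\omega$ onto $\RR\phi_1$, so that $a>0$. Since $\lambda_1$ is a simple eigenvalue, $\|\omega-a\phi_1\|^2\leq C(\Lambda-\lambda_1)\|\omega\|^2$. It suffices to take $s_3$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:global}]
We have $-\phi_1'(r)/r\geq c>0$ on $(0,1]$. By \eqref{bd:Ub} we can therefore fix $A$ such that every radial $f$ with $\|f-\phi_1\|_*\leq1/A$ belongs to $\cA_A$. Let $\eps_*,\delta_*,T,C$ be given by Theorem~\ref{th:local}. Choose $\eps\leq\eps_*$ such that $Ce^{\lambda_1T}\eps^{2/3}\leq1/A$. Let $s_3$ and $a$ be given by Lemma~\ref{lem:entry}, and put $s_2=s_3+T$.

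The function $a^{-1}\omega(s_3+\cdot)$ solves \eqref{eq:NS} with $\delta$ replaced by $\delta/a$. If $\delta/a>\delta_*$, then \eqref{bd:merge} holds trivially with $\bom=ae^{-\lambda_1(s-s_3)}\phi_1$ and a large constant $C$. Otherwise we apply Theorem~\ref{th:local} with $\bom^{in}=\phi_1$ and $\tau=T/2$. We obtain a radial profile $\bom(s_2)$, which we continue by the heat equation, such that
\[
\|\omega(s_2)-\bom(s_2)\|\leq Ce^{-c\delta^{-1/20}},\qquad\big\|a^{-1}e^{\lambda_1(s-s_3)}\bom(s)-\phi_1\big\|_*\leq1/A .
\]
The second bound holds at $s=s_2$, and its left-hand side is nonincreasing in $s$. So $a^{-1}e^{\lambda_1(s-s_3)}\bom(s)\in\cA_A$ for all $s\geq s_2$. This gives the monotonicity of $\bom$ and the lower bound in \eqref{bd:merge}.

Lemma~\ref{lem:stab} holds for every $\delta$, so we may apply it after multiplying $\omega$ and $\bom$ by a constant. Doing so on consecutive intervals of length $(\log2)/\lambda_1$, we get
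\[
\|\omega(s)-\bom(s)\|\leq Ce^{C(s-s_2)}e^{-c\delta^{-1/20}}\qquad\text{for }s\geq s_2 .
\]
On the other hand, \eqref{eq:laws} gives $\|\omega(s)\|+\|\bom(s)\|\leq Ce^{-\lambda_1(s-s_2)}$. A weighted geometric mean of these two bounds yields \eqref{bd:merge}, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}{\rm(ii)} and Corollary~\ref{cor:time}]
We may assume $s_1\leq(1-\rr^2)/8$. By Lemma~\ref{lem:laws}, the function $N^{-1}\omega(s_1)$ satisfies the hypotheses of Theorem~\ref{th:global} with $\kappa=(1-\rr^2)/2$. Applying that theorem with $\delta/N$ in place of $\delta$ proves (ii).

Since $\cP_0\bom=\bom$, estimate \eqref{bd:merge} gives the upper bound in the corollary. For the lower bound, let $U$ be the union of the balls $B(\zeta_j(s),s^{1/4})$. By \eqref{bd:persist}, $\int_U\omega\geq N-Cs^{1/7}$. The set $U$ meets each circle centered at the origin in a fraction $\cO(s^{1/4})$ of its length, so $\int_U\cP_0\omega\leq Cs^{1/4}$. Since $N\geq2$, we have $\|\omega-\cP_0\omega\|_1>1$ for all $s\leq s_1$, if $s_1$ is small enough.
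\end{proof}

\end{document}
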